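\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{fact}{Fact}
\newtheorem*{thm-others}{Theorem}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ol}{\overline}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Tr}{Tr}

\title{Multiple zeros of harmonic polynomials, real coefficients and knots}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\deg p=n>\deg q=m\ge1$ and $d=\gcd(n,m)$. We show that $p+\ol q$ has at most $(m+1)n+d(n-m-1)$ zeros counted with multiplicity, and that each zero has multiplicity at most $mn+d(n-m)$. Both bounds are attained for all $n$ and $m$. For real coefficients, we complement the bound $n^2-n$ of Khavinson, Lee and Saez on the zeros off the coordinate axes by one that is linear in $n$ and optimal up to $O(m)$, and we find all degrees for which $n^2-n$ is attained.
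\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

The subject of this paper is the Fundamental Theorem of Algebra for \emph{harmonic polynomials}
$$h(z)=p(z)+\ol{q(z)},\qquad \deg p=n>\deg q=m\ge1 .$$
We write $d=\gcd(n,m)$ throughout. As in the classical theorem, we count zeros with multiplicity. The \emph{multiplicity} $\mu(z_0)$ of a zero $z_0$ is the intersection multiplicity at $z_0$ of the algebraic curves $\re h=0$ and $\im h=0$. A zero is \emph{simple}, that is $\mu=1$, exactly when the Jacobian $|p'|^2-|q'|^2$ does not vanish there. Let $M(h)$ be the sum of the multiplicities of all zeros of $h$ in $\CC$.

Wilmshurst \cite{Wil} deduced from B\'ezout's theorem that $M(h)\le n^2$, and showed that this is sharp for $m=n-1$. For $m=1$ the maximal number of distinct zeros is $3n-2$, by Khavinson and \'Swi\k{a}tek \cite{KS} and Geyer \cite{Gey}. Lee, Lerario and Lundberg \cite{LLL} disproved Wilmshurst's conjectural formula for the intermediate degrees and proposed the upper bound $2m(n-1)+n$. Our starting point is the following result.

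\begin{thm-others}[Khavinson, Lee and Saez {\cite[Theorems 1--3]{KLS}}]
If $p$ and $q$ have real coefficients, then $h$ has at most $n^2-n$ zeros off the coordinate axes. For all $n>m$, some harmonic polynomial has at least $\max(3n-2,\,m^2+m+n)$ zeros.
\end{thm-others}

Further lower bounds were found by Lee and Saez \cite{LS} for $m=n-2$, and by Lundberg \cite{Lun}, who obtained $\lceil n\sqrt m\rceil$. Recently Lundberg, Rosen and Zhang \cite{LRZ} proved that there are at most $(4m+1)n-5m$ distinct zeros.

Our first two theorems give the exact answer when multiplicities are counted.

\begin{thm}\label{thm:total}
For all $n>m\ge1$,
$$M(h)\le M_{n,m}:=(m+1)n+d\,(n-m-1).$$
Equality holds for $h(z)=z^n+\im z^m$.
\end{thm}

\begin{thm}\label{thm:single}
Every zero of $h$ has multiplicity at most $mn+d\,(n-m)$. Equality holds for the zero of $z^n+\im z^m$ at the origin.
\end{thm}

Next, let $Y_{n,m}$ be the maximal total multiplicity of the zeros off the coordinate axes, taken over all $p,q$ with real coefficients.

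\begin{thm}\label{thm:real} Let $n>m\ge1$.
\begin{itemize}
\item[(a)] $Y_{n,m}\le (m+2)n-m-d$.
\item[(b)] $Y_{n,m}=n^2-n$ if $m=n-1$ or $(n,m)=(3,1)$. In all other cases $Y_{n,m}<n^2-n$.
\item[(c)] Some $h$ with real coefficients has at least $(m+2)n-14m$ simple zeros off the coordinate axes.
\end{itemize}
\end{thm}

\noindent{\it Remark.}
\begin{itemize}
\item[(i)] We have $M_{n,1}=3n-2$ and $M_{n,n-1}=n^2$. In general $M_{n,m}$ exceeds the lower bound $m^2+m+n$ of \cite{KLS} by $(m+d)(n-m-1)$.
\item[(ii)] The axes cannot be included in Theorem \ref{thm:real}(a). If one of $n/d$, $m/d$ is even, the substitution $z\mapsto e^{i\pi/(2d)}z$ turns $z^n+\im z^m$ into a multiple of a harmonic polynomial with real coefficients. Its total count exceeds the bound in (a) by $(d-1)(n-m)$.
\item[(iii)] Theorem \ref{thm:real} gives $Y_{n,m}=(m+2)n-O(m)$ with an absolute implied constant. We have not determined $Y_{n,m}$ exactly, and the constant $14$ is not optimized.
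\end{itemize}

\begin{cor}
The bound $2m(n-1)+n$ conjectured in \cite{LLL} holds even with multiplicities. For fixed $m$,
$$\liminf_{n\to\infty}\frac{M_{n,m}}n=m+2,\qquad \limsup_{n\to\infty}\frac{M_{n,m}}n=2m+1 .$$
\end{cor}

\begin{proof}
Since $d\le m$, we have $M_{n,m}\le(2m+1)n-m(m+1)$. Both $d=1$ and $d=m$ occur for infinitely many $n$.
\end{proof}

Our last theorem explains why the arithmetic of the degrees affects the growth rate. Call $h$ \emph{primitive} if it is not of the form $h_1\circ W$, with $h_1$ a harmonic polynomial and $W$ an analytic polynomial of degree at least $2$.

\begin{thm}\label{thm:prim}
If $h$ is primitive, then
\begin{itemize}
\item[(a)] $M(h)\le (m+2)n-m-d$;
\item[(b)] every zero of $h$ has multiplicity at most $mn+n-m$.
\end{itemize}
\end{thm}

The proof of (a) builds on the idea of \cite{LRZ}: in a symmetric product of the plane, the non-real solutions of the complexified equation become double points of a surface, and four-dimensional topology forces many double points. We apply this idea to the parametrized curve $z\mapsto(p(z),q(z))$ and estimate only the positive double points. For (b) we also use the semicontinuity of knot invariants under deformations of singularities, in the manner of Borodzik and Livingston \cite{BL}.

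Section \ref{sec:proofs} derives Theorems \ref{thm:total}, \ref{thm:single} and \ref{thm:real}(a),(b) from Theorem \ref{thm:prim}, which is proved in Section \ref{sec:knots}. Theorem \ref{thm:real}(c) is proved in Section \ref{sec:constr}.

\section{Proofs of Theorems \ref{thm:total}, \ref{thm:single} and \ref{thm:real}(a),(b)}\label{sec:proofs}

From now on we change the sign of $q$ and write $h=p-\ol q$. Put $f^*(w)=\ol{f(\ol w)}$. The system
\begin{equation}\label{eq:system}
F:=p(z)-q^*(w)=0,\qquad G:=p^*(w)-q(z)=0
\end{equation}
has leading forms proportional to $z^n$ and $w^n$. It therefore has exactly $n^2$ solutions in $\CC^2$, counted with multiplicity. A zero $z_0$ of $h$ corresponds to the solution $(z_0,\ol z_0)$, whose multiplicity is $\mu(z_0)$.

By the polynomial form of L\"uroth's theorem \cite[\S1.2]{Sch}, we have $\CC(p,q)=\CC(W)$ for a unique monic polynomial $W$ with $W(0)=0$, and $p,q$ are polynomials in $W$. Thus
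$$h=h_1\circ W\quad\text{with $h_1$ primitive.}$$
Let $e=\deg W$, which divides $d$. Put $n_1=n/e$, $m_1=m/e$, $d_1=d/e$, and let $\mu_1$ denote multiplicities for $h_1$. If $W$ has local degree $e_z$ at $z$, then $(W,W^*)$ has local degree $e_z^2$ at $(z,\ol z)$. Hence
\begin{equation}\label{eq:comp}
\mu(z)=e_z^2\,\mu_1(W(z)).
\end{equation}
The $e_z$ add up to $e$ over each fibre of $W$. So for any set $S$ of zeros of $h$,
\begin{equation}\label{eq:sum}
\sum_{z\in S}\mu(z)\le e\,M(h_1)+\sum_{z\in S}(e_z-1)\,e_z\,\mu_1(W(z)),\qquad \sum_{z\in S}(e_z-1)\le e-1 .
\end{equation}

\subsection{Proof of Theorems \ref{thm:total} and \ref{thm:single}}\label{sec:trinomial}

By \eqref{eq:comp} and Theorem \ref{thm:prim}(b),
$$\mu(z)\le e^2(m_1n_1+n_1-m_1)=mn+e(n-m).$$
By \eqref{eq:sum} and both parts of Theorem \ref{thm:prim},
\begin{align*}
M(h)&\le e\,(m_1n_1+2n_1-m_1-1)+(e-1)\,e\,(m_1n_1+n_1-m_1)\\
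&=(m+1)n+e\,(n-m-1).
\end{align*}
Since $e\le d$, both upper bounds follow.

Now take $h=z^n+\im z^m$, which belongs to the class studied in \cite{Lun}. The curve $\im h=0$ consists of $n$ lines, that is, of the $2n$ rays $z=re^{i\pi j/n}$ with $j\in\mathbb Z/2n\mathbb Z$. On the $j$-th ray,
$$\re h=(-1)^jr^n+r^m\sin(\pi jm/n).$$
The sine vanishes on exactly $d$ of the lines. Adding the orders of $\re h$ along the $n$ lines gives
$$\mu(0)=dn+(n-d)m=mn+d(n-m).$$
The other $2(n-d)$ rays form pairs $\{j,-j\}$ with opposite sines. Exactly one ray of each pair carries a zero with $r>0$, and this zero is simple. Hence $M(h)=\mu(0)+n-d=M_{n,m}$. \qed

\subsection{Proof of Theorem \ref{thm:real}(a)}

A real translation of $z$ moves all zeros off the imaginary axis. So $Y_{n,m}$ is the maximal total multiplicity of the \emph{non-real} zeros.

If $p$ and $q$ are real, then $W^*=W$ by uniqueness, and so $h_1$ has real coefficients. We claim that every non-real zero $z$ with $e_z\ge2$ satisfies
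\begin{equation}\label{eq:claim}
e_z\,\mu_1(W(z))\le e\,m_1n_1 .
\end{equation}
Note that $e_{\ol z}=e_z$. If $W(z)$ is real, then $z$ and $\ol z$ lie in one fibre, so $e_z\le e/2$. Theorem \ref{thm:prim}(b) gives $\mu_1\le2m_1n_1$, and \eqref{eq:claim} follows. If $W(z)$ is not real, its conjugate is another zero of $h_1$ of the same multiplicity, so $2\mu_1\le M(h_1)\le3m_1n_1$ by Theorem \ref{thm:prim}(a). Also $2(e_z-1)\le e-1$, whence $e\ge 2e_z-1\ge 3e_z/2$. Again \eqref{eq:claim} follows.

By \eqref{eq:sum} and \eqref{eq:claim}, the non-real zeros have total multiplicity at most
$$e\,(m_1n_1+2n_1-m_1-d_1)+(e-1)\,e\,m_1n_1=(m+2)n-m-d. \qed$$

\subsection{Proof of Theorem \ref{thm:real}(b)}

For real coefficients, $F-G$ is divisible by $z-w$. So the solutions of \eqref{eq:system}, with multiplicities, split into the $n$ points $(\zeta,\zeta)$ with $p(\zeta)=q(\zeta)$ and a residual system of $n^2-n$ points. The latter contains the non-real zeros, and we recover $Y_{n,m}\le n^2-n$.

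For $m=n-1$, equality holds for Wilmshurst's example $\re z^n+i\im(z-1)^n$. For $(n,m)=(3,1)$, the polynomial $z^3+3z+2\ol z$ has the six non-real zeros $\pm i$ and $(\pm1\pm i\sqrt7)/2$. For $m\le n-3$, part (a) gives $Y_{n,m}\le n^2-2n+2<n^2-n$.

There remains the case $m=n-2$, $n\ge4$. Suppose that the residual system consists entirely of non-real zeros. After a real translation of $z$ and a real scaling of $h$,
$$p=z^n+az^{n-2}+\cdots,\qquad q=bz^{n-2}+\cdots .$$
Let $\Tr$ denote the sum over all solutions of \eqref{eq:system}. For large $R$, the logarithmic residue formula \cite{AY} gives
$$\Tr(z^jw^k)=\frac1{(2\pi i)^2}\iint_{|z|=|w|=R}z^jw^k\,\frac{p'(z)p'(w)-q'(z)q'(w)}{FG}\,dz\,dw .$$
On this torus,
$$\frac1{FG}=\sum_{\alpha,\beta\ge0}\frac{q(w)^\alpha q(z)^\beta}{p(z)^{\alpha+1}p(w)^{\beta+1}} .$$
Let $j,k<n$. Comparing degrees shows that only terms with $\alpha=\beta$ contribute. Among these we need $2\alpha\le\min(j,k)$ for the part with $p'p'$, and $2\alpha+2\le\min(j,k)$ for the part with $q'q'$. Let $s_j$ be the power sums of the roots of $p$, so that $s_0=n$, $s_1=0$, $s_2=-2a$. We obtain $\Tr(z^jw^k)=s_js_k$ when $\min(j,k)\le1$, and
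$$\Tr(z^2w^2)=s_2^2+(nb)^2-(mb)^2=4a^2+4(n-1)b^2 .$$

Let $\sigma_j$ be the power sums of the roots of $p-q$, and put $X=-\sigma_2=2(a-b)$. Subtracting the points $(\zeta,\zeta)$ leaves the following sums over the non-real zeros, with multiplicities:
\begin{gather*}
\sum|z|^2=X,\qquad \sum z^2=X-2an,\\
\sum z\ol z^{\,3}=-\sigma_4,\qquad \sum|z|^4=4a^2+4(n-1)b^2-\sigma_4 .
\end{gather*}
The first line gives $0\le a\le X/n$. It also gives $|z|^2<X/2$ for each non-real zero, since the sum has more than two terms and they come in conjugate pairs. The second line then yields
$$4a^2+(n-1)(X-2a)^2=\sum\big(|z|^4-z\ol z^{\,3}\big)\le2\sum|z|^4<X^2 .$$
The left side decreases in $a$ on $[0,X/n]$. It is therefore at least
$$\frac{4+(n-1)(n-2)^2}{n^2}\,X^2,$$
which is at least $X^2$ for $n\ge4$. This is a contradiction. \qed

\section{Topology of the curve $(p,q)$: Proof of Theorem \ref{thm:prim}}\label{sec:knots}

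In this section $h$ is primitive, so $\CC(p,q)=\CC(z)$. Consequently there are only finitely many pairs $s\ne t$ at which $\gamma=(p,q):\CC\to\CC^2$ takes the same value.

We use the knot concordance invariants $\tau(J)$ of Ozsv\'ath and Szab\'o \cite{OS} and $\Upsilon_J(t)$ of Ozsv\'ath, Stipsicz and Szab\'o \cite{OSS}. Both vanish on the unknot. If $J_-$ is obtained from $J_+$ by changing a positive crossing to a negative one, then
$$0\le\tau(J_+)-\tau(J_-)\le1,\qquad \Upsilon_{J_+}(t)\le\Upsilon_{J_-}(t)\quad(0\le t\le1).$$
A smooth proper immersion of a surface is \emph{normal} if its only multiple points are interior transverse double points. A normally immersed concordance factors into concordances and crossing changes, one of the corresponding sign for each double point \cite[\S2]{OwS}. This gives our first fact. Balls carry the complex orientation, so nodes of complex curves are positive.

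\begin{fact}\label{fact:double}
\textup{(i)} If a knot $J\subset\partial B^4$ bounds a normally immersed disc with $c_+$ positive double points and any number of negative ones, then $\tau(J)\le c_+$.

\textup{(ii)} Let $J_0$ and $J_1$ be knots in the inner and outer boundary of a spherical shell. If they bound a normally immersed annulus with only positive double points, then $-\Upsilon_{J_0}\le-\Upsilon_{J_1}$ on $[0,1]$.
\end{fact}

\begin{fact}[\cite{Liv}]\label{fact:braid}
If a knot $J$ is the closure of a braid with $n$ strands and exponent sum $\nu$, then $2\tau(J)\ge \nu-n+1$.
\end{fact}

For a branch of a complex plane curve, let $\Gamma$ be the semigroup of orders of holomorphic functions on it, and let $\delta$ be the number of gaps of $\Gamma$. Put $r(j)=\#(\Gamma\cap[0,j))$. This is the codimension of the space of functions of order at least $j$.

\begin{fact}[\cite{OSS}, {\cite[\S4]{BL}}]\label{fact:semigroup}
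If $J$ is the knot of the branch, then
$$-\Upsilon_J(2x)=2\min_{j\ge0}\big(r(j)+x(\delta-j)\big),\qquad 0\le x\le1 .$$
\end{fact}

The standard properties of branches used below can be found in \cite{Wall}.

\subsection{Proof of Theorem \ref{thm:prim}(a)}

We first split the multiple zeros. The perturbation that does this may have arbitrarily large degree.

\begin{lemma}\label{lem:split}
Let $D$ be an open disc containing all zeros of $h$. There are analytic polynomials $f$, arbitrarily small on $D$, such that $h+\re f$ has at least $M(h)$ simple zeros in $D$.
\end{lemma}

\begin{proof}
Write $h=u+iv$, and let $z_1,\dots,z_s$ be its zeros. Near $z_i$ we have $v=\im\zeta^k$ in a conformal coordinate $\zeta$. So $\{v=0\}$ consists of $k$ smooth arcs through $z_i$, and $\mu(z_i)$ is the sum of the orders of vanishing of $u$ at $z_i$ along these arcs. We keep $v$ fixed and change $u$ in steps.

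Let $K\ge1$ be the largest of all these orders, say on an arc through $z_1$. Add to $u$ the function
$$\eps\re\Big(c\,(z-z_1)^{K-1}\prod_{i>1}(z-z_i)^{K+1}\Big),$$
with $c\in\CC$ chosen so that it has order exactly $K-1$ on every arc through $z_1$. On an arc through $z_1$ where $u$ had order $K$, the new function has the form $t^{K-1}(tA(t)+\eps B(t))$ with $A(0)B(0)\ne0$. For small $\eps\neq0$, the order thus drops by one and a simple root appears at a small $t\ne0$. This root is a simple zero of the harmonic function, since $\nabla v\neq0$ there. All other orders are unchanged, and the simple zeros created earlier persist.

Repeat until all the orders are $0$. Each unit of $M(h)$ has then produced a simple zero.
\end{proof}

Next consider the map
$$\Phi=(p+\ol q,\;p\,\ol q):\CC\to\CC^2,$$
which records the unordered pair $\{p,\ol q\}$ (cf.\ \cite{LRZ}). For large $R$, the set $\Delta=\{|p+\ol q|\le R\}$ is a smooth closed disc, and $p+\ol q$ is an $n$-fold covering from $\partial\Delta$ to a circle. Let $\mathcal B=\{|x|\le R,\ |y|\le R'\}\subset\CC^2$, with $R'\gg R$ and with rounded corners. Then $\Phi$ maps $\Delta$ properly into the ball $\mathcal B$.

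\begin{lemma}\label{lem:infinity}
For large $R$, the map $\Phi$ embeds $\partial\Delta$ as a knot $J\subset\partial\mathcal B$ with
$$2\tau(J)\ge(n-1)(n-m-1)+d-1 .$$
\end{lemma}

\begin{proof}
For $0\le s\le1$, let $J_s$ be the image of the curve $\{|p+s\ol q|=R\}$ under $(p+s\ol q,\,p\,\ol q)$. For large $R$, on each of these curves $\gamma$ is injective and $|p|>|q|$. The map $(a,b)\mapsto(a+sb,ab)$ is injective on $\{|a|>|b|\}$, because $a$ is the larger root of $T^2-(a+sb)T+sab$. So the $J_s$ form an isotopy of closed $n$-braids over the circle $|x|=R$, with $J_1=J$.

The strands of $J_0$ are $y_i=x\,\ol{q(z_i)}$, where $z_1,\dots,z_n$ are the roots of $p(z)=x$. The exponent sum $\nu$ is the winding number of
$$\prod_{i\ne j}(y_i-y_j)=x^{n(n-1)}\,\ol{\mathcal D(x)},\qquad \mathcal D(x)=\prod_{i\ne j}\big(q(z_i)-q(z_j)\big).$$
Here $\mathcal D$ is a nonzero polynomial, so $\nu=n(n-1)-\deg\mathcal D$.

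As $x\to\infty$ we may write $z_j=c\,e^{2\pi ij/n}x^{1/n}+O(1)$. Every factor of $\mathcal D$ is $O(|x|^{m/n})$. The $n(d-1)$ factors with $n\mid m(i-j)$ are even $O(|x|^{(m-1)/n})$. Hence $\deg\mathcal D\le m(n-1)-(d-1)$ and $\nu\ge(n-1)(n-m)+d-1$. Now apply Fact \ref{fact:braid}.
\end{proof}

Take $R$ so large that $z$ and $\ol w$ lie in the interior of $\Delta$ for every solution $(z,w)$ of \eqref{eq:system}. Let $D\supset\Delta$ be a larger disc centred at $0$. Add to $p$ and $q$ polynomials that are small near $\ol D$, and define $h$, $\Phi$ and $\Delta\subset D$ from the new pair. By Lemma \ref{lem:split} we may assume that $h$ now has $N$ simple zeros in $\Delta$, where $N$ is at least the original value of $M(h)$. The knot type of $J$ is unchanged, and \eqref{eq:system} still has $n^2$ solutions in $D\times D$.

Now add to $p$ and $q$ much smaller generic quadratic polynomials. Their values at any three points can be prescribed, and so can their value and derivative at one point. By Sard's theorem we may therefore assume the following on $\Delta$:
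\begin{itemize}
\item the zeros of $h$ are simple and have distinct images under $\Phi$;
\item $p'$ and $q'$ have no common zero;
\item off the zeros of $h$, all multiple points of $\Phi$ are transverse double points.
\end{itemize}
For the last item we use that $(a,b)\mapsto(a+b,ab)$ is locally biholomorphic where $a\ne b$. For the same reason, $\Phi$ is an immersion off the zeros of $h$. It is an immersion at the zeros too, because its first component has Jacobian $|p'|^2-|q'|^2\ne0$. A zero and a non-zero of $h$ never have the same image. So $\Phi|_\Delta$ is a normal immersion.

A double point $\Phi(s)=\Phi(t)$ is of one of two kinds.

\emph{First kind: $p(s)=p(t)$ and $q(s)=q(t)$.} This is a node of the holomorphic curve $(p,q)$. Conjugating the second coordinate reverses the orientation of $\CC^2$, so this double point of $\Phi$ is negative.

\emph{Second kind: $p(s)=\ol{q(t)}$ and $p(t)=\ol{q(s)}$.} Then $(s,\ol t)$ and $(t,\ol s)$ are two solutions of \eqref{eq:system} that do not come from zeros of $h$.

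Hence $N+2c_+\le n^2$. By Fact \ref{fact:double}(i) and Lemma \ref{lem:infinity},
$$N\le n^2-(n-1)(n-m-1)-d+1=(m+2)n-m-d. \qed$$

\subsection{Proof of Theorem \ref{thm:prim}(b)}

Return to the unperturbed $h$. Let $z_0$ be a zero of multiplicity $\mu$ and index $\iota$, the winding number of $h$ on a small circle about $z_0$. We attach an integer $g\ge1$ to $z_0$. For $g=1$ the bound will follow from part (a) and the argument principle. For $g\ge2$ it will follow from an estimate on the singularity of $\gamma$ at $z_0$.

We have $\re h=\im U$ and $\im h=\im V$, where $U$ and $V$ are obtained from $i(p-q)$ and $p+q$ by subtracting their real values at $z_0$. Thus $(V,U)$ is the curve $\gamma$ in other complex affine coordinates. After exchanging $U$ and $V$ if necessary, there is a conformal coordinate $\zeta$ at $z_0$ in which
$$V=\zeta^k,\qquad U=\sum_{i\ge k}a_i\zeta^i .$$
For $\eta^{2k}=1$, the order of $\im U$ along the line $\eta\RR$ is $\mu_\eta=\min\{i:a_i\eta^i\notin\RR\}$. The multiplicity $\mu$ is the sum of these orders over the $k$ lines.

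Let $K$ be the largest $\mu_\eta$. Rotating $\zeta$ and changing the sign of $V$ if needed, we may assume that $K$ is attained at $\eta=1$. Then $a_i\in\RR$ for $i<K$, and $a_K\notin\RR$. For $\omega^k=1$ put
$$o(\omega)=\ord_\zeta\big(U(\omega\zeta)-U(\zeta)\big),\qquad o(1)=\infty .$$
Then $\mu_\eta=\min(K,o(\eta^2))$, so
\begin{equation}\label{eq:mu}
\mu=\sum_{\omega^k=1}\min\big(K,o(\omega)\big).
\end{equation}
Define
$$g=\gcd\big(\{k\}\cup\{i\le K:a_i\ne0\}\big).$$

\begin{lemma}\label{lem:index}
$|\iota|\le g$. In particular $|\iota|\le k\le\mu$.
\end{lemma}

\begin{proof}
Counting the points of a small circle at which $\im V=0$ gives
$$\pm2\iota=\sum_{\eta^{2k}=1}\eta^k\sgn\im U(t\eta)\qquad\text{for small }t>0 .$$
Let $g'=\gcd(\{k\}\cup\{i<K:a_i\ne0\})$, so that $g=\gcd(g',K)$. If $\eta^{2g'}\ne1$, then $\mu_\eta<K$. The leading coefficient $a_{\mu_\eta}$ is then real, and the terms of $\eta$ and $\ol\eta$ cancel. If $\eta^{2g'}=1$, then $\mu_\eta=K$, and the term of $\eta$ is $\sgn\im(a_K\eta^{K+k})\ne0$.

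As $\eta$ runs over the $2g'$-th roots of unity, $a_K\eta^{K+k}$ runs $\gcd(2g',K+k)\le2g$ times over a set of equally spaced points on a circle. None of these points is real, so the numbers above and below the real axis differ by at most one. Thus $|2\iota|\le2g$.
\end{proof}

Let $J_0$ be the knot of the branch of $\gamma$ at $z_0$.

\begin{lemma}\label{lem:lower}
With $x=1/g$, we have $-\Upsilon_{J_0}(2x)\ge x(1-x)\,\mu$.
\end{lemma}

\begin{proof}
Let $\Gamma$ and $\delta$ belong to the branch $(\zeta^k,U(\zeta))$. Let $\Gamma'$ and $\delta'$ belong to the truncated branch
$$\xi\mapsto\Big(\xi^{k/g},\ \sum_{i\le K}a_i\xi^{i/g}\Big).$$
Both parametrizations are injective germs. The Puiseux characteristic of the second is an initial part of that of the first, divided by $g$. The same then holds for the standard generators of the semigroups, so $g\Gamma'\subset\Gamma$. Hence $r(j)\ge j/g-\delta'$ for all $j$, and Fact \ref{fact:semigroup} gives
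$$-\Upsilon_{J_0}(2x)\ge x\,(2\delta-2g\delta').$$

We have $o(\omega)\le K$ if $\omega^g\ne1$, and $o(\omega)\ge K+1$ if $\omega^g=1$. Let $A$ be the sum of the $o(\omega)$ over the $k-g$ roots of the first type. By \eqref{eq:mu}, $\mu=A+gK$. The formula $2\delta=\sum_{\omega\ne1}(o(\omega)-1)$, applied to each of the two branches, gives
$$2\delta\ge A-(k-g)+(g-1)K,\qquad 2\delta'=\frac A{g^2}-\Big(\frac kg-1\Big).$$
Therefore $2\delta-2g\delta'\ge(1-x)(A+gK)=(1-x)\mu$.
\end{proof}

The first step of the next proof is one half of the known description of these invariants by multiplicity sequences; see \cite{BN,FK}. A related estimate for singular points of polynomial curves, obtained by other means, is in \cite{BZ}.

\begin{lemma}\label{lem:upper}
For $0\le x\le1/2$, we have $-\Upsilon_{J_0}(2x)\le x(1-x)\,mn$.
\end{lemma}

\begin{proof}
\emph{Step 1.} We prove the same bound for the knot $J_1$ of the branch
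$$\gamma_1(z)=(z^n+z^{n+1},\,z^m).$$
Let $c_1\ge\dots\ge c_l\ge2$ be its multiplicities under successive blow-ups, until it becomes smooth. They come from the Euclidean algorithm for $(n,m)$. That is, they are sides of squares cut successively from an $n\times m$ rectangle, so $\sum c_i^2\le mn$. Also $2\delta=\sum c_i(c_i-1)$.

Put $b_i=\lfloor xc_i\rfloor$. Require a function to vanish to order $b_1$ at the origin. Then require its pull-back, divided by the $b_1$-th power of the equation of the exceptional curve, to vanish to order $b_2$ at the next centre, and so on. These are at most $\frac12\sum b_i(b_i+1)$ linear conditions. They force order at least $j=\sum b_ic_i$ on the branch, so $2r(j)\le\sum b_i(b_i+1)$. By Fact \ref{fact:semigroup},
\begin{align*}
-\Upsilon_{J_1}(2x)&\le\sum\big[b_i(b_i+1)+xc_i(c_i-1-2b_i)\big]\\
&=\sum\big[x(1-x)c_i^2+(b_i-xc_i)(b_i+1-xc_i)\big]\le x(1-x)\,mn .
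\end{align*}

\emph{Step 2.} By Fact \ref{fact:double}(ii), it remains to join $J_0$ to $J_1$ by an annulus with only positive double points. Scale the coordinates of $\CC^2$ so that $p$ and $q$ are monic. For large $\rho>|z_0|$, the annulus $\mathcal A=\{\rho\le|z|\le2\rho\}$ has the following property:
\begin{itemize}
\item[($*$)] the curve is immersed at each point of $\mathcal A$, and no other point has the same image as a point of $\mathcal A$.
\end{itemize}
Let $\chi$ be a smooth function equal to $0$ for $|z|\le\rho$ and to $1$ for $|z|\ge2\rho$. Put
$$\gamma^\eps=(p+\eps\chi z^{n+1},\,q).$$
For small $\eps>0$ this curve still satisfies ($*$), because $q^{-1}(q(\mathcal A))$ is compact. It is holomorphic off $\mathcal A$ and equals $\gamma$ near $z_0$. After rescaling the source and the target, it becomes
$$z\mapsto\big(\eps^np(z/\eps)+\chi(z/\eps)z^{n+1},\ \eps^mq(z/\eps)\big).$$
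As $\eps\to0$ this tends to $\gamma_1$ locally uniformly, and with all derivatives away from $0$. So for small $\eps$, the preimage of a fixed Milnor ball of $\gamma_1$ is a disc whose boundary is mapped to a knot of type $J_1$. Fix such an $\eps$.

Add to the two components of $\gamma^\eps$ small generic quadratic polynomials multiplied by $(z-z_0)^L$. For large $L$, this does not change the Puiseux characteristic at $z_0$. By Sard's theorem, the punctured disc $z\ne z_0$ is now immersed, has only transverse double points, and avoids the image of $z_0$. Property ($*$) persists on the disc. So both sheets at each double point are holomorphic, and the double point is positive. Removing a small ball about the image of $z_0$ leaves the required annulus.
\end{proof}

We now finish the proof of Theorem \ref{thm:prim}(b). If $g\ge2$, Lemmas \ref{lem:lower} and \ref{lem:upper} give $\mu\le mn$.

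Let $g=1$, so that $\iota\le1$ by Lemma \ref{lem:index}. The indices of all zeros of $h$ add up to $n$, since $p$ dominates on large circles. By Lemma \ref{lem:index}, the zeros other than $z_0$ therefore have total multiplicity at least $n-1$. Part (a) gives
$$\mu\le(m+2)n-m-d-(n-1)\le mn+n-m. \qed$$

\section{Construction of real polynomials with many zeros}\label{sec:constr}

Here we prove Theorem \ref{thm:real}(c). We start from a real harmonic polynomial $h_1$ of anti-analytic degree one that has a multiple zero at the origin. We compose it with $z^m$ and then split the multiple zero.

\begin{lemma}\label{lem:h1}
Let $2\le j\le k$ be even. There is a real polynomial $E$ of degree $k$, with positive leading coefficient and $E(w)=O(w^j)$ at $0$, such that $h_1(w)=\re w+E(w)$ has the following properties:
\begin{itemize}
\item[(i)] $h_1$ has at least $3k-2j-2$ simple non-real zeros;
\item[(ii)] $\im h_1-A\re h_1=O(|w|^{2j-1})$ at $0$, for a real polynomial $A$ in $\re w,\im w$ with $A(0)=0$.
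\end{itemize}
\end{lemma}

\begin{proof}
Take $E=\lambda E_0$, where $\lambda>0$ is small and
$$E_0(w)=w^j\prod_{l=1}^{(k-j)/2}(w^2+l^2).$$
Write $w=x+iy$. The polynomial $\varphi(y)=E_0(iy)$ is real. Hence $\im E_0=xB(x,y)$ for a real polynomial $B$ with $B(0,y)=-\varphi'(y)$ and $B=O(|w|^{j-1})$. With $A=\lambda B$ we get $\im h_1-A\re h_1=-\lambda^2B\re E_0$, which proves (ii).

The zeros of $h_1$ are the solutions of
$$x+\lambda\re E_0=0,\qquad xB=0 .$$
We exhibit three disjoint families of simple non-real zeros.

First, each of the $k-j$ nonzero roots $y$ of $\varphi$ gives a zero $iy$. The Jacobian of $h_1$ there is $\lambda^2\varphi'(y)^2\ne0$.

Second, by Rolle's theorem $\varphi'$ has $k-j$ nonzero real roots, all simple, and $\varphi\neq0$ at each of them. By the implicit function theorem, each such root $y$ gives a transverse intersection of $x+\lambda\re E_0=0$ and $B=0$ near $iy$. There $x=-\lambda\varphi(y)+O(\lambda^2)\ne0$, so this is a simple zero of $h_1$.

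Third, with $t=\lambda^{1/(k-1)}$ we have $t\,h_1(w/t)\to\re w+w^k$ as $\lambda\to0$. Up to a rotation of $w$ and a sign, the limit is $w^k+\im w$. By Section \ref{sec:trinomial} it has $k-1$ simple nonzero zeros, and only $w=-1$ is real. This gives $k-2$ large simple non-real zeros of $h_1$.
\end{proof}

If $n\ge6m$, let $k\ge6$ be the largest even integer with $mk\le n$. Let $j$ be the even integer with $2j\in\{k+4,k+6\}$. Then $j\le k$ and $m(2j-1)>n$. Take $h_1$ and $A$ from Lemma \ref{lem:h1}. The number of simple non-real zeros of $h_1(z^m)$ is at least
$$m(3k-2j-2)\ge m(2k-8)\ge 2n-12m .$$
If $n<6m$, take $h_1(w)=\re w$ and $A=0$. The lower bound $2n-12m$ is then negative and holds trivially.

In both cases put
$$h(z)=h_1(z^m)+\eps\,(z-\eta)^n,\qquad \eps>0,\quad 0<\eta\le1 .$$
This polynomial has real coefficients and degrees exactly $n$ and $m$. Fix $\eps$ so small that the simple non-real zeros just counted persist, away from the origin, for all such $\eta$. Substitute $z=\eta\zeta$. As $\eta\to0$, Lemma \ref{lem:h1}(ii) and the inequality $m(2j-1)>n$ give the coefficientwise limits
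$$\eta^{-m}\re h\longrightarrow\re\zeta^m,\qquad \eta^{-n}\big(\im h-A(z^m)\re h\big)\longrightarrow\eps\im(\zeta-1)^n .$$
For $n<6m$ these limits are immediate.

As in Wilmshurst's example, the limiting zero sets are two pencils of lines. The first consists of $m$ non-horizontal lines through $0$. The second consists of the real axis and $n-1$ other lines through $1$. Each line of the first pencil crosses at least $n-2$ of these $n-1$ lines, transversally and at non-real points. For small $\eta$, these crossings give $m(n-2)$ further simple non-real zeros of $h$ near the origin.

In total $h$ has at least $2n-12m+m(n-2)=(m+2)n-14m$ simple non-real zeros. A real translation moves them off the imaginary axis. \qed

\end{document}
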